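\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,geometry,enumitem,hyperref}

\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Res}{Res}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem*{claim}{Claim}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Existential Closedness in type $A_1$]{Existential Closedness for Shimura varieties of type $A_1$}
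\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Existential Closedness for all finite products of Hilbert modular varieties, Shimura curves and other quaternionic Shimura varieties, with the uniformisation defined on a full power of $\C\setminus\R$. That is, every free and broad variety meets the graph of the uniformisation in a Zariski dense set. For powers of the modular curve this is a recent theorem of Aslanyan. In higher rank, freeness no longer forces the relevant unipotent orbits to be dense. We overcome this with a conservation law for intersections with their closures, and by applying Ax--Schanuel to a family of solutions together with its complex conjugate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Unlikely and likely intersections}

The Ax--Schanuel theorem for a Shimura variety \cite{MPT} explains all intersections of excessive dimension between an algebraic variety and the graph of the uniformisation. It leads to two further problems. The Zilber--Pink conjecture concerns intersections which should not occur for dimension reasons. Existential Closedness, which originates in Zilber's work on exponentiation \cite{Zil}, asks whether those which should occur actually do.

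Both appear in Aslanyan's paper \cite{Asl22}, where a functional form of Pila's Modular Zilber--Pink with Derivatives conjecture is deduced from Ax--Schanuel and differential Existential Closedness \cite{AEK}. The latter produces solutions in differential fields. In this paper we look for solutions in the complex numbers.

\subsection{Modular Existential Closedness}

For the $j$-function the complex problem was stated as a conjecture by Aslanyan and Kirby \cite{AK}. Eterovi\'c and Herrero \cite{EH} treated varieties which project dominantly to the domain, and Gallinaro \cite{Gal} treated products of a M\"obius variety with an algebraic variety. Eterovi\'c and Zhao \cite{EZ} posed the problem for Shimura varieties and extended results of this kind to them.

Recently Aslanyan \cite{Asl26} settled the modular case. The conjecture is false on the upper half-plane $\h$, but it is true once $j$ is extended to $\C\setminus\R$ by $j(z)=j(-z)$. He suggests that his method may generalise to Shimura varieties, provided that it yields an analogue of his approximation theorem. We consider all Shimura varieties uniformised by a power of $\h$, since they admit the same extension. For these the direct analogue of the approximation theorem fails (Example \ref{example}).

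\subsection{Shimura varieties of type $A_1$}

Let $N$ be a finite set, whose elements we call \emph{factors}. For each $a\in N$ take a totally real field $F_a$ and a quaternion algebra $D_a$ over $F_a$. Assume that the set $I_a$ of real places at which $D_a$ splits is non-empty, and fix splittings there. The $\Q$-group $G_a=\Res_{F_a/\Q}(D_a^\times/\mathbb{G}_m)$ then has real points acting on
\[X_a=(\C\setminus\R)^{I_a}.\]
Let $S_a$ be the quotient of $\h^{I_a}$ by an arithmetic subgroup of $G_a(\Q)$ preserving it. This is an irreducible algebraic variety. It is a Hilbert modular variety when $D_a=M_2(F_a)$, and a modular or Shimura curve when $|I_a|=1$.

Every component of $X_a$ is mapped onto $\h^{I_a}$ by some element of $G_a(\Q)$. Choosing one such element for each component, we extend the quotient map to $\pi_a:X_a\to S_a$. Our result holds for all choices. For $A\subseteq N$ we put $I_A=\bigsqcup_{a\in A}I_a$ and $d_A=|I_A|$, and denote by $G_A,X_A,S_A$ the products over $A$. The subscript is dropped when $A=N$, and all products of the $\pi_a$ are denoted by $\pi$. A \emph{weakly special} subvariety of $X$ is an irreducible component of the preimage of a weakly special subvariety of $S$. It is \emph{proper} if it has positive codimension.

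\begin{definition}
Let $V\subseteq\C^I\times S$ be an irreducible algebraic variety, with projections $Z\subseteq\C^I$ and $W\subseteq S$.
\begin{itemize}[leftmargin=0.5cm]
\item $V$ is \emph{broad} if for every $A\subseteq N$ its projection to $\C^{I_A}\times S_A$ has dimension at least $d_A$.
\item $V$ is \emph{free} if $Z$ meets $X$, $Z$ is not contained in the Zariski closure of a proper weakly special subvariety of $X$, and $W$ is not contained in a proper weakly special subvariety of $S$.
\end{itemize}
\end{definition}

\subsection{Main result}

\begin{theorem}[Existential Closedness]\label{main}
Let $V\subseteq\C^I\times S$ be free and broad. Then the points of $V$ of the form $(z,\pi(z))$, with $z\in X$, are Zariski dense in $V$.
\end{theorem}

There is no restriction on the number of factors, on their dimensions or on repetitions among them, and they need not be compact. When every $\pi_a$ is the $j$-function, this is \cite[Theorem 1.1]{Asl26} together with its corollary on Zariski density. The following example shows what is new in higher rank.

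\begin{example}\label{example}
Let $S$ be the square of a Hilbert modular surface, and for distinct $c,c'\in\h$ let $Z=\{((t,c),(t,c')):t\in\C\}$. This line lies in the Zariski closure of no proper weakly special subvariety. Nevertheless its image under $\pi$ is far from dense. For $t\in\h$ it lies in the image of a circle bundle over the diagonal, a closed set of real dimension $5$ in a space of real dimension $8$. Theorem \ref{main} asserts that $\pi(Z\cap X)$ still meets every hypersurface $W\subseteq S$ which is not weakly special, and does so in a Zariski dense subset of $W$.
\end{example}

We therefore prove a more general statement, about equations twisted by an unspecified real point of a $\Q$-subgroup $H\subseteq G$ (Section \ref{systems}). The proof is an induction with two moves. The first sends a non-constant coordinate to the real line and enlarges $H$ (Section \ref{real-line}). Its analytic part is taken from \cite{Asl26}: one approximates by M\"obius maps to second order, applies Ratner's theorem, and concludes by Rouch\'e's theorem.

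The second move is needed when a minimal subsystem has no non-constant coordinate left. We then have to show that an algebraic variety meets a real orbit as in the example. We prove that the average number of intersections is unchanged when the constants $c,c'$ are moved (Section \ref{conservation}). The solutions found must not make any of the remaining arguments of $\pi$ real, and this is shown in Section \ref{core}.

\begin{remark}
Derivatives of $\pi$ are not allowed in Theorem \ref{main}. We do not settle Existential Closedness with derivatives, nor the Zilber--Pink conjecture studied in \cite{Asl22}.
\end{remark}

\subsection*{Notation and conventions}

\begin{itemize}[leftmargin=0.5cm]
\item The letters $a,b$ denote factors and $i,k,l$ denote places. Thus $z_i$ is a coordinate, while $z_a$ and $z_A$ are tuples. Transcendence degrees are over $\C$ unless indicated otherwise. A superscript $+$ denotes the identity component of a real Lie group.

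\item A \emph{very general} point is one outside a suitable countable union of proper algebraic (or analytic) subsets. If a holomorphic map $\phi$ on a connected neighbourhood of a real point has Zariski dense image, then $\phi$ sends very general real points to very general points.

\item The \emph{base} generated by some rational functions on an irreducible variety $V$ is a variety $B$ such that $\C(B)$ is the relative algebraic closure in $\C(V)$ of the field they generate. We shrink $V$ and $B$ so that $V\to B$ is a smooth morphism with irreducible fibres. A given rational function is constant on a very general fibre if and only if it lies in $\C(B)$.

\item Passing to finite covers, we assume that the arithmetic groups are torsion-free. Then $S$ is smooth, $\pi$ is a covering map on each component of $X$, and $\pi$ is invariant under an arithmetic subgroup $\Gamma=\prod_a\Gamma_a$ of $G(\R)^+$.
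\end{itemize}

\section{Background on special relations}\label{background}

The group $G_\R$ is a product of absolutely simple groups $G_i$, one for each real place $i$ of each $F_a$. We have $G_i=\PGL_2$ for $i\in I$, and the other $G_i$ are compact. The absolute Galois group of $\Q$ permutes the places of each $F_a$ transitively.

A connected $\Q$-subgroup $H\subseteq G$ is semisimple if and only if its projection to every $G_i$ is trivial or surjective. By Goursat's lemma, $H_\R$ is then a product of simple groups, embedded diagonally in groups $\prod_{i\in\nu}G_i$ for pairwise disjoint sets of places $\nu$. We call these sets the \emph{nodes} of $H$. A node is either contained in $I$, in which case it is called \emph{split}, or disjoint from $I$.

The Galois orbits of nodes correspond to the $\Q$-simple factors of $H$. At most one such factor projects non-trivially to a given $G_a$, and every node of that factor then contains a place of $F_a$.

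\begin{definition}
Let $i\neq k$ lie in a split node of $H$. There is a unique $\gamma\in\PGL_2(\R)$ with $g_k=\gamma g_i\gamma^{-1}$ for all $g\in H$. The equation $z_k=\gamma z_i$ is a \emph{tie} of $H$. The Galois conjugates of the isomorphism $G_i\to G_k$ which join split places give further ties of $H$. The conjunction of all these ties is a \emph{special relation}.
\end{definition}

There are countably many special relations. In Example \ref{example} one of the two ties of a special relation holds and the other fails.

The weakly special subvarieties of $X$ are the complex totally geodesic orbits $T(\R)^+z$ of semisimple $\Q$-subgroups $T$ (see \cite{Moo}). In our case this has the following meaning. Let $u:\cA\to X$ be a holomorphic map on a connected manifold, and let $\langle u\rangle$ be the smallest weakly special subvariety containing its image. Then $\langle u\rangle$ is cut out of a component of $X$ by fixing those $u_a$ which are constant and imposing the ties of a semisimple group $T$, which is non-trivial exactly on the other factors. In particular, $\langle u\rangle$ is proper if and only if some $u_a$ is constant or $u$ satisfies a special relation.

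\begin{lemma}\label{rigid}
Let $i,k$ belong to split nodes of $H$, let $w,w'\in\C$ and let $\eta\in\PGL_2(\C)$. Suppose that $g_kw'=\eta g_iw$ for all $g\in H(\C)$. Then $i$ and $k$ lie in the same node, $\eta$ is the matrix of the corresponding tie (the identity if $i=k$), and $w'=\eta w$.
\end{lemma}
\begin{proof}
If the nodes were different, $g_i$ and $g_k$ would vary independently. So $g_k=\gamma g_i\gamma^{-1}$ for some $\gamma$. The stabiliser of $w$ in $\PGL_2(\C)$ then fixes $\gamma^{-1}w'$, whence $w'=\gamma w$. Thus $\gamma g_iw=\eta g_iw$ for all $g_i$, and $\eta=\gamma$.
\end{proof}

\section{Ax--Schanuel and other tools}

We use the theorem of Mok, Pila and Tsimerman in the following form.

\begin{theorem}[Ax--Schanuel, {\cite[Theorem 1.1]{MPT}}]\label{AS}
Let $\cA$ be a connected complex manifold, and let $u:\cA\to X$ and $y:\cA\to\C^m$ be holomorphic. If $\rk(y,u)$ denotes the generic rank of $(y,u)$, then
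\[\td\C(y,u,\pi(u))\geq\dim\langle u\rangle+\rk(y,u).\]
\end{theorem}

For $m=0$ this is the cited theorem applied to $\langle u\rangle$. The general case follows, since functions whose differentials are independent modulo $du$ are algebraically independent over $\C(u,\pi(u))$.

\begin{remark}\label{conj}
Let $\overline S$ be the complex conjugate variety. On each component of $X$, the map $u\mapsto\overline{\pi(\bar u)}$ presents $\overline S$ as an arithmetic quotient. Hence Theorem \ref{AS} also applies to $S\times\overline S$, with the group $G\times G$.
\end{remark}

\begin{theorem}[Ratner \cite{Rat}; see {\cite[\S 3]{Sha}} for the arithmetic form]\label{Ratner}
Let $U(t)$ be a unipotent one-parameter subgroup of $G(\R)$, and let $Q$ be the smallest $\Q$-subgroup containing it. Every element of $Q(\R)^+$ is a limit of elements $\gamma_mU(t_m)$ with $\gamma_m\in\Gamma$ and $t_m\to\infty$.
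\end{theorem}

We also need three standard facts.
\begin{itemize}[leftmargin=0.5cm]
\item The restriction of $\pi$ to a Siegel set is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{KUY}.
\item If holomorphic maps $\Phi_m$ from an open subset of $\C^d$ to $\C^d$ converge uniformly to a map with an isolated zero $o$, then for large $m$ the $\Phi_m$ have isolated zeros tending to $o$ (Rouch\'e).
\item The points which are not isolated in their fibre under a holomorphic map of analytic sets form an analytic subset (Cartan--Remmert, see \cite[Chapter V]{Loj}).
\end{itemize}

\section{Twisted systems}\label{systems}

\begin{definition}
A \emph{twisted system} on the set of factors $N$ consists of the following data.
\begin{itemize}[leftmargin=0.5cm]
\item A connected semisimple $\Q$-subgroup $H\subseteq G$, possibly trivial.
\item A set $P$ of split nodes of $H$. These nodes and their places are called \emph{moving}, and the other places in $I$ are called \emph{resting}.
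\item For each moving place $i$ an element $h_i\in\PGL_2(\R)$, such that $h_k=\gamma h_i$ for every tie $z_k=\gamma z_i$ in a moving node. For $\omega\in\h^P$ we write $h(\omega)=(h_i\omega_\nu)_{\nu\in P,\,i\in\nu}$.
\item A smooth irreducible variety $V$, a regular function $z_i$ on $V$ for each resting place $i$, and a morphism $s:V\to S$, such that $\C(V)$ is algebraic over $\C(z,s)$.
\end{itemize}
Put $u(g,x,\omega)=g\cdot(z(x),h(\omega))$. The system is \emph{solvable} if for some $g\in H(\R)^+$ the equation
\begin{equation}\label{eq}
s(x)=\pi\big(u(g,x,\omega)\big)
\end{equation}
has an isolated solution $(x,\omega)\in V\times\h^P$. It is understood that $u(g,x,\omega)\in X$.
\end{definition}

For $A\subseteq N$ let $z_A$ be the tuple of the $z_i$ with $i\in I_A$ resting, and let $p(A)$ be the number of moving nodes meeting $I_A$. Define a predimension by
\[\delta(A)=\td\C(z_A,s_A)+p(A)-d_A.\]

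\begin{definition}
A twisted system is \emph{admissible} if the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item $\delta(A)\geq0$ for all $A\subseteq N$, and $\delta(N)=0$.
\item No $z_i$ is a real constant.
\item For very general $x\in V$, no point of $\pi^{-1}(s(x))$ satisfies a special relation.
\item As a rational map on $H_\C\times V\times\C^P$, the tuple $u$ satisfies no special relation, and no $u_a$ is constant.
\item Every $\Q$-simple factor of $H$ has a split node all of whose ties are satisfied by $u$.
\end{enumerate}
The \emph{size} of a system is $|N|$ plus the number of non-constant $z_i$.
\end{definition}

Note that $u$ satisfies a tie of $H$ if and only if $(z,h(\omega))$ does. Admissibility is unaffected by shrinking $V$. We are going to prove the following by induction on the size.

\begin{theorem}\label{twisted}
Every admissible twisted system is solvable.
\end{theorem}

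Fix an admissible system with $N\neq\emptyset$. A set $A$ is \emph{tight} if $\delta(A)=0$. We choose a minimal non-empty tight set $M$ and call it the \emph{core}. We say that the system \emph{reduces} if its solvability follows from that of an admissible system of smaller size.

\begin{lemma}\label{tight}
If $A$ is tight and $M\nsubseteq A$, then every non-constant element of $\C(z_M,s_M)$ is transcendental over $\C(z_A,s_A)$.
\end{lemma}
\begin{proof}
Both the transcendence degree and $p$ are submodular. So $A\cap M$ and $A\cup M$ are tight, and $A\cap M=\emptyset$ by minimality. The equality $\delta(A\cup M)=\delta(A)+\delta(M)$ then forces the transcendence degrees to add.
\end{proof}

\begin{lemma}\label{all-moving}
If some factor has no resting place, then the system reduces.
\end{lemma}
\begin{proof}
Let $a$ be such a factor. All split nodes of the $\Q$-simple factor of $H$ which acts on $X_a$ are moving, so $u$ satisfies all their ties. By (S4) there are no such ties, that is, this factor of $H$ is $G_a$ itself. Now
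\[0\leq\delta(N\setminus\{a\})=\td\C(z_{N\setminus\{a\}},s_{N\setminus\{a\}})-\dim V\leq0,\]
so forgetting $a$ gives an admissible system on the same $V$. An isolated solution of it extends to one of the original system, because $\pi_a$ is a covering map from each component of $X_a$ onto $S_a$.
\end{proof}

\section{Sending a coordinate to the real line}\label{real-line}

\begin{proposition}\label{moveA}
Suppose that $z_{i_0}$ is non-constant for some resting $i_0\in I_{a_0}$ with $a_0\in M$. Then the system reduces.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first deal with the factors whose arguments are determined by $z_{i_0}$. Consider sets $K\subseteq N\setminus\{a_0\}$ on which $H$ is trivial, together with the base $B$ generated by $z_{i_0},z_K,s_K$ and a holomorphic map $\phi:\Delta\to B$ on a disc with real centre. We require that $\dim B=d_K+1$, that $\phi(\Delta)$ is Zariski dense, and that
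\begin{equation}\label{Keq}
z_{i_0}(\phi(t))=t,\qquad s_K(\phi(t))=\pi\big(z_K(\phi(t))\big).
\end{equation}
Such data exist for $K=\emptyset$. We freely replace $\Delta$ by smaller discs with real centres.

Suppose that for some $a\notin K$ the group $H$ is trivial on $G_a$, and all $z_i$ with $i\in I_a$ lie in $\C(B)$ and are not identically real on $\phi(\Delta\cap\R)$. Then $a\neq a_0$. Put $K'=K\cup\{a\}$. The tuple $s_a$ has transcendence degree $d_a$ over $\C(B)$. Indeed, otherwise $\td\C(z_{i_0},z_{K'},s_{K'})\leq d_{K'}$, so $K'$ would be tight with $z_{i_0}$ algebraic over $\C(z_{K'},s_{K'})$, contrary to Lemma \ref{tight}. Thus the base $B'$ for $K'$ is a generically finite cover of $B\times S_a$. By (S4) and the density of $\phi$, the variety $\langle z_{K'}\circ\phi\rangle$ has dimension $d_{K'}$. Theorem \ref{AS} shows that $(\phi,\pi(z_a\circ\phi))$ has Zariski dense image in $B\times S_a$. Hence it lifts locally to $B'$, at points where the cover is \'etale, and we may replace $K$ by $K'$.

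We repeat this until no such $a$ remains. By construction, the equations \eqref{Keq} locally determine the point $\phi(t)\in B$ from $t$.

Let $R$ be the set of resting places $i$ such that $z_i\in\C(B)$ and $f_i=z_i\circ\phi$ is real on $\Delta\cap\R$. It contains $i_0$ and is disjoint from $I_K$. By (S2) the $f_i$ are non-constant, and we may assume that their derivatives do not vanish.

\medskip\noindent\textbf{Step 2.} Next we enlarge $H$. For $r\in\Delta\cap\R$ and $i\in R$ let $h_{i,r}\in\PGL_2(\R)$ be given by $f_i(r+w)=h_{i,r}(w)+O(w^3)$. Put $v_t(w)=w/(1+tw)$. Let $U_r(t)\in G(\R)$ have the component $h_{i,r}v_th_{i,r}^{-1}$ at each $i\in R$, and the identity elsewhere.

Let $Q$ be the smallest $\Q$-subgroup containing $gU_rg^{-1}$ for all $r$ and all $g\in H(\R)^+$. It is normalised by $H$, and we put $H'=QH$. At a place $i\in R$ the group $H'$ contains unipotent subgroups with different fixed points $f_i(r)$, so it projects onto $G_i$, and hence onto all its conjugates. It is trivial on every factor which misses $R$ and on which $H$ is trivial. Therefore $H'$ is semisimple, and it is trivial on $K$.

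Fix a very general real $r$ and write $h_i=h_{i,r}$ for $i\in R$. There are only countably many $\Q$-subgroups, so for very general $g\in H(\R)^+$ the smallest one containing $gU_rg^{-1}$ is $Q$. Since $H'(\R)^+=Q(\R)^+H(\R)^+$, Theorem \ref{Ratner} shows that every $g'\in H'(\R)^+$ is a limit
\begin{equation}\label{limit}
g'=\lim_m\gamma_mg_mU_r(t_m),\qquad\gamma_m\in\Gamma,\quad g_m\in H(\R)^+,\quad t_m\to\infty.
\end{equation}

Call the set $R$ and the nodes in $P$ \emph{bundles}. Each bundle is a union of nodes of $H'$, and the $h_i$ are compatible with the ties of these nodes. For the nodes in $P$ this holds because $H\subseteq H'$. If $z_k=\gamma z_i$ is a tie of $H'$ with $i\in R$, then $k\in R$, as $U_r$ is non-trivial at $i$. Comparing fixed points for varying $r$ gives $f_k=\gamma f_i$, so $h_k=\gamma h_i$.

\medskip\noindent\textbf{Step 3.} We define the smaller system. Let $N'=N\setminus K$, and let $V'$ be the fibre of $V$ over the very general point $\phi(r)\in B$. For $A\subseteq N'$ define $\delta'(A)$ in the same way as $\delta$, but on $V'$ and counting bundles in place of moving nodes. Then
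\[\delta'(A)=\td\C(z_{i_0},z_{A\cup K},s_{A\cup K})-1+p(A\cup K)+\epsilon(A)-d_{A\cup K},\]
where $\epsilon(A)$ is $1$ if $I_A$ meets $R$ and $0$ otherwise. If $\epsilon(A)=1$ or $\delta(A\cup K)>0$, this is clearly non-negative. In the remaining case $A\cup K$ is tight and omits $a_0$, and Lemma \ref{tight} gives $\delta'(A)=0$. Also $\delta'(N')=0$.

We can remove nodes from the bundles, keeping $\delta'\geq0$, until each bundle consists of a single node of $H'$. This is the usual proof of Rado's theorem \cite{Rad}. Suppose that neither of two nodes $\nu_1,\nu_2$ of a bundle can be removed. Then there are sets $A_1,A_2$ with $\delta'(A_j)=0$, such that $I_{A_j}$ meets the bundle and does so only in $\nu_j$. The set $I_{A_1\cap A_2}$ misses the bundle. Hence submodularity gives $\delta'(A_1\cup A_2)+\delta'(A_1\cap A_2)\leq-1$, which is impossible.

Declare the remaining nodes to be moving. On the removed nodes put $z_i=h_i\sqrt{-1}$. Together with $H'$, $V'$ and the restrictions of the other $z_i$ and of $s_{N'}$, this is a twisted system of smaller size, and it satisfies (S1). We check the other conditions.

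A function $z_i$ with $i\notin R$ which becomes constant on $V'$ lies in $\C(B)$, and its value is not real since $r$ is very general. This gives (S2). Condition (S3) passes to very general fibres.

On each node, $H'(\C)$ acts transitively on the tuples satisfying the ties of that node. So the Zariski closure of the image of the new map $u'$ contains $u_{N'}(g,x,\omega)$ for all $g\in H(\C)$, $x\in V'$ and $\omega$. A special relation for $u'$ would therefore hold for $u$ over a very general fibre, and hence identically. If $u'_a$ were constant, we could have added $a$ to $K$ in Step 1. This proves (S4).

Finally, a $\Q$-simple factor of $H'$ either has a node in $R$, or has a node contained in one of the nodes provided by (S5) for $H$. In both cases $u'$ satisfies the ties of that node, so (S5) holds.

\medskip\noindent\textbf{Step 4.} Suppose that $(x_0,\omega^0)$ is an isolated solution of the new system for some $g'\in H'(\R)^+$. We now restore the removed nodes. For a node $\nu$ removed from a bundle $\beta$, choose $\rho_\nu\in\PSL_2(\R)$ with $\rho_\nu\omega^0_\beta=\sqrt{-1}$. Let $m_\lambda$ be the M\"obius map which fixes $\pm\sqrt{-1}$ and has derivative $\lambda$ at $\sqrt{-1}$, and let $m_0$ be the constant $\sqrt{-1}$. For $i\in\nu$, replace the constant $z_i$ by $h_im_{\lambda_\nu}\rho_\nu\omega_\beta$.

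We get a holomorphic family of equations, with parameters $\lambda_\nu\in\C$, all of which are satisfied by $(x_0,\omega^0)$. The parameters for which this solution is not isolated form an analytic set not containing $0$. Such a set cannot contain the torus $|\lambda_\nu|=1$. On that torus the tuples $(h_im_{\lambda_\nu}\rho_\nu h_i^{-1})_{i\in\nu}$ lie in $H'(\R)^+$, and can be absorbed into $g'$. After changing $g'$ in this way, $(x_0,\omega^0)$ is an isolated solution in $V\times\h^P\times\h$ of
\begin{equation}\label{limiteq}
z_{i_0}(x)=r,\qquad s(x)=\pi\Big(g'\cdot\big((z_i(x))_{i\notin R},\ h(\omega),\ (h_i\omega_R)_{i\in R}\big)\Big).
\end{equation}
Here the first equation and the equations for $K$ force $x\in V'$ near $x_0$, by Step 1. There are $d_N+1$ equations and, as $\delta(N)=0$, equally many unknowns.

\medskip\noindent\textbf{Step 5.} Write $g'$ as in \eqref{limit}. For $\omega_R$ near $\omega_R^0$ we have $v_t\omega_R\sim1/t$. Using the identity $1/v_{-t}(w)=1/w-t$, we get
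\[h_iv_{-t}h_i^{-1}f_i(r+v_t\omega_R)=h_iv_{-t}\big(v_t\omega_R+O(t^{-3})\big)=h_i\omega_R+O(1/t).\]
Since $\pi$ is $\Gamma$-invariant, the equations
\[z_{i_0}(x)=r+v_{t_m}\omega_R,\qquad s(x)=\pi\Big(g_m\cdot\big((z_i(x))_{i\notin R},\ h(\omega),\ (f_i(r+v_{t_m}\omega_R))_{i\in R}\big)\Big)\]
converge uniformly to \eqref{limiteq} near $(x_0,\omega^0)$. By Rouch\'e's theorem they have an isolated solution nearby when $m$ is large. Near $x_0$ the equations for $K$ imply $z_i(x)=f_i(z_{i_0}(x))$ for $i\in R$, and the first equation determines $\omega_R$ from $x$. So we have found an isolated solution of \eqref{eq} with $g=g_m$.
\end{proof}

\section{Conservation of intersections}\label{conservation}

In this section and the next we assume that neither Lemma \ref{all-moving} nor Proposition \ref{moveA} applies. Thus every factor has a resting place, and $z_M$ is a constant tuple $z^0$. It is indexed by the set $C$ of resting places in $I_M$.

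By (S4), $H$ is non-trivial on every factor in $M$. Write $H=H_0\times H_1$, where $H_0$ is the product of those $\Q$-simple factors $H_\alpha$ which act non-trivially on $X_M$. We use the following notation.
\begin{itemize}[leftmargin=0.5cm]
\item $P_0$ is the set of moving nodes of $H_0$, and $p=|P_0|=p(M)$.
\item $L\cong\h^p$ is the set of tuples $h(\omega)$, $\omega\in\h^{P_0}$, restricted to $I_M$.
\item $\cH\subseteq H_0(\R)^+$ is the product of the groups $\PSL_2(\R)$ belonging to the resting nodes of $H_0$, and $\cH_\C$ is its complexification. Every $H_\alpha$ has a resting node.
\item $X_C$ is the component of $(\C\setminus\R)^C$ containing $z^0$. The group $\cH$ acts properly on it.
\item $W\subseteq S_M$ is the Zariski closure of $s_M(V)$.
\end{itemize}
As $M$ is tight, $W$ has codimension $p$. For $a\in M$ we have $\td\C(s_a)\geq d_a-p(\{a\})\geq1$. So by (S3), $W$ lies in no proper weakly special subvariety.

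\subsection{A transversal intersection for other constants}

We start by finding an intersection after changing $z^0$. The use of Ax--Schanuel to obtain transversality is familiar from the study of likely intersections, see \cite{ES}.

\begin{lemma}\label{transversal}
For some $z\in X_C$ the manifold $L\times\{z\}$ meets $\pi^{-1}(W)$ transversally at a smooth point.
\end{lemma}
\begin{proof}
Let $o$ be a very general point of $\pi^{-1}(W)$ in the component of $X_M$ containing $L\times X_C$. For $i\in I_M$ take a tangent vector at $o$ of hyperbolic length $1$ in the $i$-th direction, and let $e_i$ be its image in the normal space of $\pi^{-1}(W)$.

Let $P'\subseteq P_0$ and $J=I_M\cap\bigcup P'$, and let $\rho$ be the rank of $(e_i)_{i\in J}$. Fixing the coordinates outside $J$, we cut out of $\pi^{-1}(W)$ a manifold germ at $o$ of dimension $|J|-\rho$. Let $A$ be the set of factors which are non-constant on it. Since $o$ satisfies no special relation, Theorem \ref{AS} gives
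\[|J\cap I_A|+\dim W-\td\C(s_{M\setminus A})\geq d_A+|J|-\rho.\]
Together with $\delta(M\setminus A)\geq0$ this yields
\[\rho\geq|J\setminus I_A|+p-p(M\setminus A)\geq|P'|.\]
The last inequality holds because a node in $P'$ either meets $J\setminus I_A$, or is one of the $p-p(M\setminus A)$ nodes in $P_0$ which miss $I_{M\setminus A}$.

By Rado's theorem on independent transversals \cite{Rad}, we can pick one place from each node in $P_0$ so that the corresponding $e_i$ form a basis. Hence the determinant of the $p$ vectors $\sum_{i\in\nu\cap I_M}\lambda_ie_i$ is a non-zero polynomial in $\lambda$, and it is non-zero at some point with all $|\lambda_i|=1$. This means that $g(L\times\{z^0\})$ meets $\pi^{-1}(W)$ transversally at $o$ for some $g\in\PSL_2(\R)^{I_M}$.

The existence of a transversal intersection is an open condition on $g$. Each $\Gamma_a$ is an irreducible lattice, and $C$ meets each $I_a$ with $a\in M$. So $\Gamma_M\cdot\PSL_2(\R)^C$ is dense in $\PSL_2(\R)^{I_M}$, and by $\Gamma$-invariance we may take $g\in\PSL_2(\R)^C$.
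\end{proof}

\subsection{The conservation law}

The manifolds $L\times\{gz\}$, with $g\in\cH$, carry an invariant transverse measure. They should therefore define a closed current, as in \cite{RS}, whose intersection number with $W$ does not depend on $z$. The point is to check that nothing is lost in the cusps.

\begin{proposition}\label{conserve}
The set of $g\in\cH$ for which $L\times\{gz^0\}$ meets $\pi^{-1}(W)$ has positive Haar measure.
\end{proposition}
\begin{proof}
Let $Y=L\times X_C$, with the projection $q:Y\to X_C$. The lattice $\Lambda=\Gamma\cap H_0(\R)^+$ of $H_0(\R)^+$ acts on $Y$. Let $E$ be the union of the $|C|$-dimensional components of $Y\cap\pi^{-1}(W)$. It is $\Lambda$-invariant, and by Lemma \ref{transversal} the map $q|_E$ is a local isomorphism somewhere.

For a smooth compactly supported form $\psi$ on $X_C$ put $\psi^\natural=\int_\cH g_*\psi\,dg$. This form is $\cH$-invariant and bounded in the hyperbolic metric. If $\psi$ has top degree, let
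\[m(\psi)=\int_{\Lambda\backslash E}q^*\psi^\natural.\]

\medskip\noindent\textbf{Step 1.} We estimate volumes in the cusps. Fix a compact set $\mathcal K\subseteq X_C$, and put $Y_{\mathcal K}=L\times\cH\mathcal K$. In each split node of $H_0$ choose a \emph{reference} place in $I_M$. The reference coordinates map $Y_{\mathcal K}$ properly and equivariantly to the symmetric space of $H_0$. By reduction theory, $\Lambda\backslash Y_{\mathcal K}$ is covered by the preimages of finitely many products, over $\alpha$, of compact sets and cusp regions of $H_\alpha$.

A cusp of $H_\alpha$ is also a cusp of each $G_a$ on which $H_\alpha$ is non-trivial. We move it to $\infty$ by rational changes of coordinates in these $G_a$, after which the ties of $H_\alpha$ are affine. In this way $\Lambda\backslash Y_{\mathcal K}$ is covered by finitely many families of compact \emph{blocks}, indexed by tuples $(y_\alpha)$ with $y_\alpha\in\{1,2,4,\ldots\}$. Here $y_\alpha=1$ for a compact piece. On a block, the coordinates belonging to $H_\alpha$ have imaginary part of size comparable to $y_\alpha$. Their real parts are $O(1)$ for moving and reference places, and $O(y_\alpha)$ for the other places. Write $y=\prod_\alpha y_\alpha$, and $y_i=y_\alpha$ when $i$ belongs to $H_\alpha$.

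Cut each block into \emph{cells} by restricting the real parts at the non-reference places in $C$ to unit intervals. Each $H_\alpha$ has a reference place in $C$, so there are $O(y^{-1}\prod_{i\in C}y_i)$ cells. Any cell can be moved by a translation in $\Gamma$ into one of finitely many Siegel sets for $S_M$. Hence the intersections of the cells with $\pi^{-1}(W)$ belong, up to translation, to a single definable family. By o-minimality there is a uniform bound on the number of isolated points in their fibres under coordinate projections.

For $J\subseteq I_M$ with $|J|=|C|$ put $\theta_J=\bigwedge_{i\in J}dz_i/\im z_i$. The projection of a cell to the $i$-th coordinate has hyperbolic area $O(1/y_i)$. So the integral of $|\theta_J\wedge\bar\theta_J|$ over the part of $E$ in a cell is $O(\prod_{i\in J}y_i^{-1})$. Summing over the cells of a block $\mathcal B$, we obtain
\begin{equation}\label{volume}
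\int_{E\cap\mathcal B}|\theta_C\wedge\bar\theta_C|\ll y^{-1},\qquad\int_{E\cap\mathcal B}|\theta_J\wedge\bar\theta_J|\ll1\quad\text{if }|C\setminus J|\leq1.
\end{equation}
In particular the integral $m(\psi)$ converges absolutely.

\medskip\noindent\textbf{Step 2.} We show that $m(\psi)=c\int\psi$ for a constant $c>0$. Suppose $\int\psi=0$. Then $\psi=d\xi$ for a compactly supported form $\xi$, and $\psi^\natural=d\xi^\natural$. Take $\mathcal K$ containing the support of $\xi$. The manifold $\Lambda\backslash Y$ is complete, so it carries compactly supported functions $0\leq\chi_n\leq1$, with uniformly bounded gradients, which are eventually $1$ on any compact set. Stokes' theorem on analytic sets gives
\[\int_{\Lambda\backslash E}\chi_n\,q^*\psi^\natural=-\int_{\Lambda\backslash E}d\chi_n\wedge q^*\xi^\natural.\]
On $E$ the right-hand integrand is a combination, with bounded coefficients, of the forms $\theta_J\wedge\bar\theta_C$ with $|C\setminus J|\leq1$ and their conjugates. By \eqref{volume} and Cauchy--Schwarz, a block contributes $O(y^{-1/2})$. This bound is summable over the blocks, and each block contributes nothing for large $n$. Hence $m(\psi)=0$.

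Thus $m(\psi)=c\int\psi$ for all $\psi$. Taking $\psi\geq0$ supported near the point $z$ of Lemma \ref{transversal}, we see that $c>0$.

\medskip\noindent\textbf{Step 3.} Let $\psi_n\geq0$ have integral $1$ and supports shrinking to $z^0$. The measures $\psi_n^\natural$ converge weakly to the image $\mu$ of Haar measure under $g\mapsto gz^0$.

A fibre of $q$ meets only boundedly many cells of a block. So the contribution of $\mathcal B$ to $m(\psi_n)$ is $O\big(\psi_n^\natural(q(E\cap\mathcal B))\big)$. This is $O(y^{-1})$ uniformly in $n$, because the image of $\psi_n^\natural$ in the reference coordinates of $X_C$ is a fixed multiple of the hyperbolic measure. Since the sets $q(E\cap\mathcal B)$ are compact, we may pass to the limit and get
\[0<c\ll\sum_{\mathcal B}\mu\big(q(E\cap\mathcal B)\big).\]
Therefore $\mu(q(E))>0$, as required.
\end{proof}

\section{Solving the core}\label{core}

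\subsection{Genericity of the solutions}

\begin{proposition}\label{generic}
There are a connected open set $\mathcal U\subseteq\cH_\C$ meeting $\cH$ and a holomorphic map $\omega:\mathcal U\to\h^{P_0}$ such that
\[g\mapsto\Big(g,\ \omega(g),\ \pi\big(gz^0,h(\omega(g))\big)\Big)\]
maps $\mathcal U$ onto a Zariski dense subset of $\cH_\C\times\C^{P_0}\times W$. Moreover, for almost every $g\in\cH$ the intersection of $L\times\{gz^0\}$ with $\pi^{-1}(W)$ is discrete.
\end{proposition}
\begin{proof}
Consider the pairs $(g,\omega)\in\cH_\C\times\h^{P_0}$ for which $gz^0\in X_C$ and $u=(gz^0,h(\omega))$ lies in $\pi^{-1}(W)$. They form a countable union of connected complex manifolds, on each of which the projection to $\cH_\C$ has constant rank. The images of those of less than full rank meet $\cH$ in a null set. By Proposition \ref{conserve}, there is a piece of full rank whose image meets $\cH$.

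It is thus enough to prove that every piece $\cA$ of full rank has dimension $\dim\cH_\C$ and Zariski dense image in $\cH_\C\times\C^{P_0}\times W$. Indeed, the intersection in the statement is then countable for almost every $g$, and a countable analytic set is discrete.

Each factor in $M$ has a resting place, so no $u_a$ is constant on $\cA$. Hence $\langle u\rangle$ is defined by the ties of a semisimple group $T\subseteq G_M$ which is non-trivial on every factor. Let $\kappa$ be the codimension of $\langle u\rangle$. Form the bipartite multigraph whose vertices are the split nodes of $H_0$ and those of $T$, and in which each $i\in I_M$ is an edge joining the two nodes that contain it. At a node of $T$, or at a moving node of $H_0$, the functions $u_i$ on the incident edges are related by constant M\"obius maps.

\begin{claim}
This graph has no cycles, and no path in it joins two different resting nodes.
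\end{claim}

Take a path between resting nodes which has no resting node in its interior, and let $i$ and $k$ be its first and last edges. Then $g_kz_k^0=\eta g_iz_i^0$ for all $g$, with a constant $\eta$. By Lemma \ref{rigid} the two ends coincide, and $z^0$ satisfies the tie of $H$ between $i$ and $k$. This proves the second assertion.

Now take a simple cycle, and let $i,k$ be its edges at some node of $H_0$. By (S4), some split Galois conjugate of the tie between $i$ and $k$ fails. The corresponding conjugate of the cycle again consists of split places, since it is connected. So we may assume that the tie itself fails. Then its node is resting, and it is the only resting node on the cycle. The previous paragraph, applied to the whole cycle, shows that the tie holds. This contradiction proves the claim.

Delete the resting nodes, leaving their edges dangling. Each component is then a tree with $e\leq1$ dangling edges. If it has $n_1$ moving nodes and $n_2$ nodes of $T$, its contribution to $\kappa$ is the number of its edges minus $n_2$, namely $n_1-1+e$. Hence $p-\kappa$ is the number of components with $e=0$. All functions $u_i$ in a component are M\"obius images of one of them, and they lie in $\C(g)$ if $e=1$. Therefore $\td\C(g,\omega)\leq\dim\cH_\C+p-\kappa$.

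Theorem \ref{AS} now gives
\[\dim\cH_\C+p-\kappa+\td\C(\pi(u))\ \geq\ \td\C(g,\omega,\pi(u))\ \geq\ d_M-\kappa+\dim\cA.\]
We know that $\td\C(\pi(u))\leq\dim W=d_M-p$ and $\dim\cA\geq\dim\cH_\C$. So equality holds everywhere. In particular $\pi(u)$ is Zariski dense in $W$, which forces $\kappa=0$. Thus $\td\C(g,\omega,\pi(u))=\dim\cH_\C+p+\dim W$, and we are done.
\end{proof}

\subsection{The remaining factors}

We would like to substitute a solution of the core into the other equations. This would be impossible if some $z_i$ outside the core were real at all the solutions just found. To exclude this, we show that a solution and its complex conjugate are algebraically independent.

\begin{proposition}\label{moveB}
Under the assumptions of Section \ref{conservation}, the system reduces.
\end{proposition}
\begin{proof}
We keep $\mathcal U$ connected, stable under complex conjugation and meeting $\cH$, and shrink it when necessary. For a holomorphic map $f$ on $\mathcal U$ put $f^*(g)=\overline{f(\bar g)}$.

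\medskip\noindent\textbf{Step 1.} Consider tight sets $K\supseteq M$ on which $H_1$ is trivial. The base $B$ generated by $z_K,s_K$ then has dimension $d_K-p$. We say that $K$ is \emph{solved} if there is a holomorphic map $\phi:\mathcal U\to B$ such that
\[s_K\circ\phi=\pi(u_K),\quad\text{where}\quad u_K(g)=g\cdot\big(z_K(\phi(g)),h(\omega(g))\big),\]
and such that
\begin{equation}\label{double}
(g,\omega,\omega^*,\phi,\phi^*)\ \text{ has Zariski dense image in }\ \cH_\C\times\C^{2p}\times B\times\overline B.
\end{equation}
By \eqref{double} we have $f\circ\phi\neq(f\circ\phi)^*$ for every non-constant $f\in\C(B)$. So $f(\phi(g))$ is not real for very general $g\in\cH$.

We make two assertions.
\begin{enumerate}[label=(\roman*)]
\item The set $K'=M$ is solved.
\item Let $K$ be solved and let $a\notin K$. If $H_1$ is trivial on $G_a$ and $z_a$ lies in $\C(B)$, then $K'=K\cup\{a\}$ is solved.
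\end{enumerate}
In case (i) the base for $K'$ is a generically finite cover of $W$. In case (ii) the inequality $\delta(K')\geq0$ shows that $K'$ is tight and that its base is a generically finite cover of $B\times S_a$.

In both cases $u_{K'}$ is already defined. It takes values in $X_{K'}$ after shrinking $\mathcal U$, by (S2) and the observation following \eqref{double}. It suffices to show that $\langle(u_{K'},u_{K'}^*)\rangle$ has dimension $2d_{K'}$. For then Theorem \ref{AS} and Remark \ref{conj} give transcendence degree at least $\dim\cH_\C+2d_{K'}$, which is the dimension of the variety in \eqref{double} for $K'$. We can then lift to the base locally, at points where the cover is \'etale.

The tuple $u_{K'}$ has no constant factor and satisfies no special relation. In case (i) this was shown in Proposition \ref{generic}, and in case (ii) it follows from (S4) and \eqref{double}. The same is true of $u^*_{K'}$. It remains to exclude a special relation between some $u_b$ and some $u_{b'}^*$.

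Such a relation contains, for every $i\in I_b$, a tie $u_k^*=\eta u_i$ with $k\in I_{b'}$. If $i$ is resting, then $k$ is resting as well, and $z_i,z_k$ are constant. In case (i) this is because $u_i\in\C(g)$, while $\omega^*$ is algebraically independent over $\C(g)$. In case (ii) it is immediate from \eqref{double}. Thus $z_b$ is constant, and by (S4) the group $H_0$ is non-trivial on $G_b$.

Fix a resting $i\in I_b$ and the corresponding tie. Then $u_i$ is non-constant, so $k$ also lies in a node of $H_0$, and $g_k\bar z_k=\eta g_iz_i$ for all $g$. By Lemma \ref{rigid}, $\eta$ is the matrix of a tie of $H_0$, or $i=k$ and $\eta=1$. The same then holds for all its Galois conjugates. One of these lies in the node provided by (S5), and for that one we have both $u_k^*=\eta u_i$ and $u_k=\eta u_i$. So $u_k$ is real for real $g$, which is absurd. This proves (i) and (ii).

\medskip\noindent\textbf{Step 2.} Starting with $M$, apply (ii) as long as possible, and let $K,B,\phi$ be the result. Fix a very general $g\in\mathcal U\cap\cH$ outside the null set of Proposition \ref{generic}. Let $V'$ be the fibre of $V$ over $\phi(g)$. We define a system on $N\setminus K$ with the variety $V'$, the group $H_1$ and the moving nodes $P\setminus P_0$. Its functions are $g_iz_i$ at the old resting places, and the constants $h_i\omega_\nu(g)$ at the places $i\in\nu\in P_0$. We shrink $V'$ to remove their poles. This system has smaller size.

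Its predimension is $A\mapsto\delta(A\cup K)$, which gives (S1). An old $z_i$ which is constant on $V'$ lies in $\C(B)$, so (S2) follows from Step 1. The point $(g,\omega(g),\phi(g))$ is very general in $\cH_\C\times\C^p\times B$. Hence (S3) and the absence of special relations in (S4) are inherited. A constant factor would allow another application of (ii), so (S4) holds. Finally (S5) is unchanged for $H_1$.

Let $(x,\omega')$ be an isolated solution of the new system for $g'\in H_1(\R)^+$. Then $(x,(\omega(g),\omega'))$ solves \eqref{eq} for the element $gg'$. Any nearby solution has the same coordinates $\omega(g)$, by the discreteness in Proposition \ref{generic}. Going through the \'etale covers of Step 1, we see that it also has the same image in $B$. So it lies on $V'$ and coincides with our solution.
\end{proof}

\section{Proof of Existential Closedness}

\begin{proof}[Proof of Theorem \ref{twisted}]
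If $N=\emptyset$, then $V$ is a point and there is nothing to solve. Otherwise one of Lemma \ref{all-moving}, Proposition \ref{moveA} and Proposition \ref{moveB} applies, and we conclude by induction on the size.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We replace $V$ by an arbitrary non-empty smooth Zariski open subset, and show that it meets the graph of $\pi$.

If $\dim V>d_N$, cut $V$ by a very general hyperplane in a projective embedding. The section is smooth and irreducible, and contains very general points of $V$. A projection of $V$ keeps its dimension on the section unless it is generically finite, in which case the dimension drops to $\dim V-1\geq d_N$. So the section is broad, and no $z_a$ or $s_a$ becomes constant on it. It acquires no special relation, so it is free. We may therefore assume that $\dim V=d_N$.

Now $V$, with its coordinate functions, the trivial group $H$ and $P=\emptyset$, is a twisted system. Broadness is (S1), freeness gives (S2)--(S4) by Section \ref{background}, and (S5) is vacuous. By Theorem \ref{twisted} there is $x\in V$ with $z(x)\in X$ and $s(x)=\pi(z(x))$.
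\end{proof}

\end{document}
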